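\documentclass{article}
\usepackage{amsfonts,amsthm,amssymb,amsmath,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\tor}{\mathrm{t}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hom}{\mathrm{Hom}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The range of the primary and secondary pairings between $K$-theory and $K$-homology}
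\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $K$-homology of a separable $C^*$-algebra has an integer-valued pairing with $K$-theory, and on the kernel of this there is a secondary pairing with values in $\Q/\Z$. Willett showed that under the UCT these two pairings determine the maximal Hausdorff quotient of $K$-homology.

We determine exactly which groups and pairings occur when the UCT is not assumed. The only constraints are topological ones. In particular, a $C^*$-algebra with zero $K$-theory can have any non-archimedean Polish abelian group as its $K$-homology, and a $C^*$-algebra with zero $K$-homology can have any countable $K$-theory. This answers two questions of Willett. The main step is an analogue for $K$-homology of Specker's theorem on products of copies of $\Z$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $A$ be a separable $C^*$-algebra and let $i\in\{0,1\}$. The $K$-homology group $K^i(A)$ is a topological group, and we write $KL^i(A)$ for its quotient by the closure of zero. The index pairing is a homomorphism
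$$
\gamma:KL^i(A)\to \Hom(K_i(A),\Z).
$$
On its kernel $kl^i(A)$, Willett \cite{Wsec} defined a natural secondary pairing
$$
\delta:kl^i(A)\to \Hom(\tor K_{1-i}(A),\Q/\Z),
$$
where $\tor$ denotes the torsion subgroup. Both targets carry the topology of pointwise convergence.

The main theorem of \cite{Wsec} is that $\delta$ is a topological isomorphism if $A$ satisfies the UCT of Rosenberg and Schochet \cite{RS}. For such $A$, the two pairings detect every class in $KL^i(A)$, and $kl^i(A)$ is compact. At the end of \cite[Section 3]{Wsec} it is asked whether compactness holds without the UCT. A related question is raised in \cite[after Definition 3.25]{Wstab}: does any $C^*$-algebra fail Brown's $K$-homology UCT \cite{Brown}, that is, the UCT with second variable $\C$? Algebras that fail the bivariant UCT have been known since the work of Skandalis \cite{Sk88}, but this does not settle either question.

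Our goal is to describe $\gamma$ and $\delta$ with no hypothesis on $A$. A topological group is \emph{non-archimedean} if its open subgroups form a neighbourhood basis at zero. The non-archimedean Polish abelian groups are exactly the inverse limits of sequences of countable discrete abelian groups. Here is the main result.

\begin{theorem}\label{main}
For $i\in\{0,1\}$, let $G_i$ be an abelian group, let $L^i$ be a topological abelian group, and let
$$
\gamma^i:L^i\to\Hom(G_i,\Z),\qquad \delta^i:\ker(\gamma^i)\to\Hom(\tor G_{1-i},\Q/\Z)
$$
be homomorphisms. The following are equivalent.
\begin{enumerate}[(a)]
\item There are a separable $C^*$-algebra $A$, isomorphisms $K_i(A)\cong G_i$, and topological isomorphisms $KL^i(A)\cong L^i$, that identify the pairings $\gamma$ and $\delta$ of $A$ with $\gamma^i$ and $\delta^i$ for both $i$.
\item For both $i$, the group $G_i$ is countable, $L^i$ is non-archimedean and Polish, $\gamma^i$ is continuous, and $\delta^i$ extends to a continuous homomorphism on $L^i$.
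\end{enumerate}
If (b) holds, then $A$ can be chosen $E$-equivalent to a commutative $C^*$-algebra. If moreover $G_0$ and $G_1$ are finitely generated, one can also arrange that $K^*(A)=KL^*(A)$.
\end{theorem}

That (a) implies (b) follows quickly from \cite{Dad,WY,Wsec}; the new content is the converse. The algebra $A$ may also be taken unital, simple and purely infinite (Remark \ref{simple}).

Our constructions use non-exact $C^*$-algebras in an essential way, and we do not determine the range of the pairings on exact or nuclear algebras. A nuclear algebra for which $\delta$ is not an isomorphism would give a negative solution to the UCT problem.

\subsection{Applications and examples}

Every conclusion that \cite[Theorem 1.1]{Wsec} draws from the UCT can fail without it.

\begin{corollary}\label{examples}
Let $L$ be a non-archimedean Polish abelian group.
\begin{enumerate}[(i)]
\item There is a separable $A$ with $K_*(A)=0$, $K^1(A)=0$ and $K^0(A)\cong L$.
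\item For any countable abelian groups $G_0$ and $G_1$, there is a separable $A$ with $K_i(A)\cong G_i$ and $K^*(A)=0$.
\item For any countable abelian torsion group $T$, every continuous homomorphism $L\to\Hom(T,\Q/\Z)$ is the secondary pairing of some separable $C^*$-algebra.
\end{enumerate}
\end{corollary}

Taking $L=\Z$ in (i) gives a $K$-homology class of infinite order that both pairings miss. For this algebra $kl^0(A)=K^0(A)$ is not compact, and the $K$-homology UCT fails. This answers both questions above.

We deduce Theorem \ref{main} from two results that apply to an arbitrary separable $C^*$-algebra. Call a $KK$-class an \emph{$E$-equivalence} if its image in $E$-theory is invertible. Such a class induces an isomorphism on $K$-theory.

\begin{theorem}\label{kill}
For every separable $C^*$-algebra $C$ there are a separable $C^*$-algebra $C^\flat$ and an $E$-equivalence in $KK(C,C^\flat)$ such that $KK^*(C^\flat,B)=0$ for every separable exact $B$.
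\end{theorem}

\begin{theorem}\label{countable}
Let $C$ be a separable $C^*$-algebra, let $L^*$ be a countable $\Z/2$-graded abelian group, and let $\theta:L^*\to K^*(C)$ be a graded homomorphism. Then there are a separable $C^*$-algebra $A$, an $E$-equivalence $\phi\in KK(C,A)$, and an isomorphism $K^*(A)\cong L^*$ under which $\phi^*=\theta$.
\end{theorem}

For example, taking $C=\C$ shows that the natural map $K^0(A)\to E(A,\C)$ can be any homomorphism from a countable abelian group to $\Z$. Skandalis \cite{Sk91} showed that $KK$-theory is not half-exact and differs from $E$-theory. Both phenomena thus occur with second variable $\C$ (see also Example \ref{first}).

Several of our tools come from earlier work. The use of Kazhdan projections in minimal tensor products goes back to Wassermann \cite{Was}. Their use to violate exactness in $K$-theory is due to Higson, Lafforgue and Skandalis \cite{HLS} and to Ozawa \cite{Oz}, and passing to a mapping cone is a standard device in that circle of ideas. In quantum information theory the same projections appear as tests for maximally entangled states \cite{AHL}. Our cancellation arguments are modelled on embezzlement of entanglement \cite{vDH}, and Section \ref{transfer sec} is influenced by the way embezzlement and noncommutative Gaussians are used in the operator space Grothendieck inequality (see \cite{RV}). Finally, Bunke and Duenzinger \cite{BD} recently showed that $\prod_\N\K$ is the product of countably many copies of $\C$ in $KK$-theory, and that it lies outside the bootstrap class. We do not use this, but Theorem \ref{specker} can be read as a computation of the $K$-homology of that product.

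\subsection{Outline of the paper}

Section \ref{prelim sec} collects background. Section \ref{kill sec} constructs an operator of non-zero index in $\B(H)\otimes\B(H)$ and uses it to prove Theorem \ref{kill}. Section \ref{transfer sec} is finite-dimensional: it moves a matrix algebra from one side of a tensor product to the other, with estimates independent of its size. Section \ref{specker sec} combines these to control the $K$-homology of products of matrix algebras. Section \ref{real sec} proves Theorems \ref{countable} and \ref{main}.

\section{Preliminaries and notation}\label{prelim sec}

In this section we fix notation and state the results that we quote.

The symbol $\otimes$ denotes the minimal tensor product of $C^*$-algebras. For a separable Hilbert space $\HH$ we write $\B(\HH)$, $\K(\HH)$ and $\mathcal{Q}(\HH)$ for the bounded operators, the compact operators and the Calkin algebra. For vectors $\xi$ and $\eta$, the rank one operator taking $\zeta$ to $\langle\eta,\zeta\rangle\xi$ is written $\xi\eta^*$. We put
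$$
\omega_d:=d^{-1/2}\sum_{i=1}^d e_i\otimes e_i\in\C^d\otimes\C^d .
$$
If $\bar x$ and $x^T$ denote the entrywise conjugate and the transpose of a matrix, then
\begin{equation}\label{omega}
(x\otimes1)\omega_d=(1\otimes x^T)\omega_d,\qquad \omega_d\omega_d^*=\int_{U(d)}u\otimes\bar u\,du .
\end{equation}

We use \cite{Bl} as a reference for $KK$-theory, and write Kasparov products as compositions. The $KK$-category of separable $C^*$-algebras is triangulated, and $c_0$-sums are countable coproducts in it \cite{MN}. The \emph{homotopy colimit} of a sequence of morphisms $C_1\to C_2\to\cdots$ is the algebra $C$ in an exact triangle
\begin{equation}\label{hocolim}
\bigoplus_n C_n\xrightarrow{1-\mathrm{shift}}\bigoplus_n C_n\to C\xrightarrow{\partial}\Sigma\bigoplus_n C_n .
\end{equation}
It satisfies $K_*(C)=\varinjlim K_*(C_n)$, and for each separable $B$ there is a Milnor sequence
\begin{equation}\label{milnor}
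0\to{\varprojlim}^1KK^{*+1}(C_n,B)\to KK^*(C,B)\to\varprojlim KK^*(C_n,B)\to0 .
\end{equation}

The functors $E^*(\,\cdot\,,B)$ also take triangles to long exact sequences and sums to products \cite{GHT}, and a morphism is an $E$-equivalence if and only if they all invert it. Hence if two of the three components of a morphism of triangles are $E$-equivalences, so is the third. Likewise, if each $C_n\to C_{n+1}$ is an $E$-equivalence, so is $C_1\to C$. As $E$-theory has long exact sequences for all extensions, the inclusion of an ideal with contractible quotient is an $E$-equivalence.

We need the following facts about the topology on $K$-homology.
\begin{enumerate}[(T1)]
\item The Kasparov product is continuous, and the components $y(k)\in K^i(A)$ of any $y\in KK^i(A,C_0(\N))$ converge to zero \cite[Theorem 3.5]{Dad}.
\item The group $KL^i(A)$ is Polish \cite{Dad}. It is an inverse limit of discrete groups \cite[Theorem 6.14]{WY}, and so is non-archimedean.
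\item If $K^*(A)$ is countable, then it is Hausdorff \cite[Corollary 7.9]{WY}. It is then discrete, by (T2) and Baire's theorem.
\end{enumerate}
We will also use that a continuous bijective homomorphism between Polish groups is a homeomorphism.

\begin{lemma}\label{lim lem}
Let $C$ be the homotopy colimit of $(C_n)$, and assume that each $K^*(C_n)$ is countable. Then the map $K^*(C)\to\varprojlim K^*(C_n)$ induces a topological isomorphism $KL^*(C)\cong\varprojlim K^*(C_n)$, where each $K^*(C_n)$ is discrete.
\end{lemma}

\begin{proof}
The map is continuous by (T1) and (T3), and onto by line \eqref{milnor}. Its target is Polish, so it suffices to show that its kernel lies in the closure of zero.

An element of the kernel has the form $\partial^*x$ with $x=(x_n)\in\prod_nK^*(C_n)$ and $\partial$ as in line \eqref{hocolim}. Every finitely supported sequence is in the image of $(1-\mathrm{shift})^*$, and so is killed by $\partial^*$. Let $y\in KK^*(\bigoplus_n C_n,C_0(\N))$ have as its restriction to $C_n$ the product of $x_n$ with the class of the characteristic function of $\{k\mid k<n\}$. Then $y(k)-x$ is finitely supported for each $k$, so every component of $y\circ\partial$ equals $\partial^*x$. By (T1), $\partial^*x$ is in the closure of zero.
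\end{proof}

From \cite{Wsec} we use that $\delta$ is natural for $KK$-classes, and that it is a topological isomorphism under the UCT. The next lemma puts this in the form we need.

\begin{lemma}\label{uct lem}
Let $G_0$ and $G_1$ be countable abelian groups. There is a separable $P$ satisfying the UCT, with $K_i(P)=G_i$, and with topological isomorphisms
$$
KL^i(P)\cong\Hom(G_i,\Z)\times\Hom(\tor G_{1-i},\Q/\Z)
$$
under which $\gamma$ is the first projection and $\delta$ is the restriction of the second.
\end{lemma}

\begin{proof}
Take $P=P^0\oplus P^1$, where $P^i$ satisfies the UCT, $K_i(P^i)=G_i$ and $K_{1-i}(P^i)=0$. On $KL^i(P^{1-i})$ the map $\gamma$ is zero and $\delta$ is a topological isomorphism. On $KL^i(P^i)$ the map $\gamma$ is onto by the UCT, and it is injective as $kl^i(P^i)\cong\Hom(0,\Q/\Z)$. It is therefore a topological isomorphism.
\end{proof}

\section{Removing $K$-homology}\label{kill sec}

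In this section we prove Theorem \ref{kill}. Subsection \ref{slant sec} shows that a Kasparov module over $R$ extends to an ideal of $R\otimes\B(\HH)$ that can be larger than $R\otimes\K(\HH)$. Subsection \ref{shift sec} finds a relation in such an ideal, and Subsection \ref{cone sec} applies it.

\subsection{Extending Kasparov modules}\label{slant sec}

For a $C^*$-algebra $R$ and a separable Hilbert space $\HH$, define
$$
J(R,\HH):=\ker\big(R\otimes\B(\HH)\to R\otimes\mathcal{Q}(\HH)\big).
$$
This ideal contains $R\otimes\K(\HH)$, with equality if $R$ is exact. As slice maps separate the points of a minimal tensor product, $y\in R\otimes\B(\HH)$ is in $J(R,\HH)$ if and only if $(\chi\otimes\id)(y)$ is compact for every $\chi\in R^*$. In particular, a completely positive map $R\to R'$ takes $J(R,\HH)$ into $J(R',\HH)$. Also, if $R'\subseteq R$ then $J(R',\HH)=J(R,\HH)\cap(R'\otimes\B(\HH))$.

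\begin{lemma}\label{slant}
Let $R$ and $B$ be separable with $B$ exact, and let $z=(\EE,\rho,F)$ be an even or odd Kasparov $(R,B)$-module. For any separable $C^*$-subalgebra $J_0$ of $J(R,\HH)$, the triple
$$
\widehat z:=(\EE\otimes\HH,\ \rho\otimes\id,\ F\otimes1)
$$
is a Kasparov $(J_0,B)$-module. If $\iota:C\to R$ is a $*$-homomorphism and $f\in\B(\HH)$ is a rank one projection with $\iota(C)\otimes f\subseteq J_0$, then $(\iota\otimes f)^*[\widehat z\,]=\iota^*[z]$.
\end{lemma}

\begin{proof}
Let $y\in J_0$, put $y':=(\rho\otimes\id)(y)$, and let $x$ be one of
$$
[F\otimes1,y'],\qquad ((F^2-1)\otimes1)y',\qquad ((F-F^*)\otimes1)y'.
$$
Approximating $y$ by sums of elementary tensors shows that $x\in\K(\EE)\otimes\B(\HH)$. The image of $x$ in $\mathcal{L}(\EE)\otimes\mathcal{Q}(\HH)$ is zero, as that of $y'$ is. Hence $x\in J(\K(\EE),\HH)$. The algebra $\K(\EE)$ embeds in $B\otimes\K$ and so is exact, whence $x\in\K(\EE)\otimes\K(\HH)=\K(\EE\otimes\HH)$.

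For the last statement, $(\iota\otimes f)^*\widehat z$ is the direct sum of $\iota^*z$ and a module on which $C$ acts as zero.
\end{proof}

\subsection{A shift operator in $\B(H)\otimes\B(H)$}\label{shift sec}

Let $p_j$ be the $j^{\text{th}}$ prime. Put $d_0:=1$, and $d_j:=p_j^2+p_j$ for $j\geq1$. Bertrand's postulate gives $d_j<d_{j+1}\leq6d_j$. Let $H_j:=\C^{d_j}$ and $H:=\bigoplus_{j\geq0}H_j$, and let $P_j$ be the projection onto $H_j$. Put $\Omega_j:=\omega_{d_j}\in H_j\otimes H_j$, and define operators on $H\otimes H$ by
$$
q_j:=\Omega_j\Omega_j^*,\qquad q:=\sum_{j\geq0}q_j,\qquad v:=\sum_{j\geq0}\Omega_{j+1}\Omega_j^*.
$$
Thus $v^*v=q$ and $vv^*=q-q_0$, where $q_0=P_0\otimes P_0$.

\begin{lemma}\label{shift}
The operators $q$ and $v$ belong to $\B(H)\otimes\B(H)$. Their images in $\B(H)\otimes\mathcal{Q}(H)$ and in $\mathcal{Q}(H)\otimes\B(H)$ are zero.
\end{lemma}

\begin{proof}
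Let $\Gamma=SL_3(\Z)$. For $j\geq1$ it acts $2$-transitively on the projective plane over $\Z/p_j$. The functions of sum zero on this plane therefore give an irreducible representation $\pi_j$ of dimension $d_j$, which we realize on $H_j$. Let $\pi_0$ be the trivial representation, and let $\pi=\bigoplus_j\pi_j$. By Schur's lemma, $q$ is the projection onto the invariant vectors of $\pi\otimes\bar\pi$. As $\Gamma$ has property (T) \cite{BHV}, this projection lies in the $C^*$-algebra generated by the operators $\pi(g)\otimes\bar\pi(g)$. So $q\in\B(H)\otimes\B(H)$.

Let $s\in\B(H)$ be the isometry given by the standard inclusions $H_j\to H_{j+1}$, and let $t:=q(s\otimes s)q$. Then $t\Omega_j=(d_j/d_{j+1})^{1/2}\Omega_{j+1}$. Hence $q\geq t^*t\geq q/6$, and $v$ is the partial isometry in the polar decomposition of $t$. It follows that $v\in C^*(t)\subseteq\B(H)\otimes\B(H)$.

Let $\chi\in\B(H)^*$. The projection $q$ commutes with each $1\otimes P_j$, and $q(1\otimes P_j)=q_j$. So $(\chi\otimes\id)(q)$ is block diagonal, with $j^{\text{th}}$ block
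$$
(\chi\otimes\id)(q_j)=d_j^{-1}\sum_{a,b=1}^{d_j}\chi(e_{ab})e_{ab}.
$$
The matrix $(\chi(e_{ab}))$ has trace norm at most $\|\chi\|$, so this block has norm at most $\|\chi\|/d_j$. Thus $(\chi\otimes\id)(q)$ is compact, and $q$ vanishes in $\B(H)\otimes\mathcal{Q}(H)$. By symmetry it vanishes in $\mathcal{Q}(H)\otimes\B(H)$. The same then holds for $v=vq$.
\end{proof}

\subsection{The mapping cone}\label{cone sec}

Choose a separable $C^*$-algebra $D$ with $\K(H)\subseteq D\subseteq\B(H)$ and $v\in D\otimes\B(H)$. Write $a\mapsto\dot a$ for the quotient map onto $\dot D:=D/\K(H)$, and let
$$
M:=\{(a,h)\in D\oplus C_0((0,1],\dot D)\mid h(1)=\dot a\}
$$
be its mapping cone. There is a short exact sequence
\begin{equation}\label{cone ses}
0\to\K(H)\to M\to C_0((0,1],\dot D)\to0 .
\end{equation}
Let $e:=(P_0,0)\in M$, a rank one projection in the ideal.

\begin{proposition}\label{one step}
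For any separable $C$, the $*$-homomorphism
$$
\iota:C\to C\otimes_{\max}M,\qquad c\mapsto c\otimes e
$$
is an $E$-equivalence. It induces the zero map on $KK^*(\,\cdot\,,B)$ for every separable exact $B$.
\end{proposition}

\begin{proof}
The sequence in line \eqref{cone ses} stays exact on applying $C\otimes_{\max}\cdot\,$, and the quotient stays contractible. So $\iota$ is an $E$-equivalence.

Let $\mathcal{T}:=C^*(v)\subseteq J(D,H)$, and consider the completely positive map $\sigma:D\to M$ given by $\sigma(a)=(a,t\mapsto t\dot a)$. Regard $M\otimes\B(H)$ as a subalgebra of
$$
(D\otimes\B(H))\oplus C_0((0,1],\dot D\otimes\B(H)).
$$
By Lemma \ref{shift}, $\mathcal{T}$ vanishes in $\dot D\otimes\B(H)$, so $(\sigma\otimes\id)(y)=(y,0)$ for all $y\in\mathcal{T}$. Thus $\sigma\otimes\id$ restricts to a $*$-homomorphism $\mathcal{T}\to J(M,H)$, which takes $q_0$ to $e\otimes P_0$.

Put $R:=C\otimes_{\max}M$. A faithful non-degenerate representation of $R$ gives commuting representations of $C$ and $M$. Hence for any $C^*$-algebra $N$, rebracketing extends to a $*$-homomorphism $C\otimes_{\max}(M\otimes N)\to R\otimes N$, natural in $N$. Applying this to $\B(H)\to\mathcal{Q}(H)$, we obtain a $*$-homomorphism
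$$
C\otimes_{\max}\mathcal{T}\to J(R,H)
$$
that takes $c\otimes q_0$ to $\iota(c)\otimes P_0$. Let $J_0$ be its image.

The map $c\mapsto c\otimes v^*v$ from $C$ to $C\otimes_{\max}\mathcal{T}$ is the orthogonal sum of $c\mapsto c\otimes q_0$ and $c\mapsto c\otimes vv^*$. It is also conjugate to the second of these by the multiplier $1\otimes v$. So $c\mapsto c\otimes q_0$ is zero in $KK$-theory, and therefore so is $\iota\otimes P_0:C\to J_0$. For any Kasparov $(R,B)$-module $z$, Lemma \ref{slant} now gives $\iota^*[z]=(\iota\otimes P_0)^*[\widehat z\,]=0$.
\end{proof}

\begin{example}\label{first}
Take $C=\C$. Then $K_0(M)\cong\Z$ is generated by $[e]$, and every class in $K^0(M)$ pairs to zero with $[e]$. So $M$ already fails the $K$-homology UCT. It also follows that $K$-homology is not half-exact on separable $C^*$-algebras. Otherwise line \eqref{cone ses} would induce a long exact sequence \cite[Section 21.4]{Bl}, and $K^0(M)\to K^0(\K(H))$ would be onto.
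\end{example}

\begin{proof}[Proof of Theorem \ref{kill}]
Put $C_1:=C$ and $C_{n+1}:=C_n\otimes_{\max}M$, with connecting maps as in Proposition \ref{one step}. Let $C^\flat$ be the homotopy colimit. Then $C\to C^\flat$ is an $E$-equivalence. If $B$ is exact, all maps in the tower $(KK^*(C_n,B))$ are zero, so $KK^*(C^\flat,B)=0$ by line \eqref{milnor}.
\end{proof}

\begin{corollary}\label{factor}
Every $\alpha\in KK(C,C')$ factors as $\psi\circ\phi$, where $\phi\in KK(C,A)$ is an $E$-equivalence and $\psi\in KK(A,C')$ induces an isomorphism on $K$-homology.
\end{corollary}

\begin{proof}
Complete $\alpha$ to a triangle $C\to C'\to N\to\Sigma C$. Complete the composition $C'\to N\to N^\flat$ to a triangle $A\xrightarrow{\psi}C'\to N^\flat\to\Sigma A$. As $K^*(N^\flat)=0$, the map $\psi^*$ is an isomorphism. The identity of $C'$ and the $E$-equivalence $N\to N^\flat$ extend to a morphism of triangles. Its remaining component $\phi$ is an $E$-equivalence with $\psi\circ\phi=\alpha$.
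\end{proof}

\section{Moving a matrix algebra across a tensor product}\label{transfer sec}

In this section we connect the two obvious copies of $M_l$ in a tensor product by a chain of embeddings, with bounds that do not depend on $l$. The length of the chain will not matter. We first say what is to be bounded.

\begin{definition}\label{tame def}
Let $X,Y,X',Y'$ be finite-dimensional Hilbert spaces. The \emph{projective norm} $\|\cdot\|_\wedge$ on operators $X\otimes Y\to X'\otimes Y'$ is the norm whose unit ball is the convex hull of the operators $a\otimes b$, where $a:X\to X'$ and $b:Y\to Y'$ are contractions.

A set of such operators, with the four spaces allowed to vary, is \emph{tame} if for each $\epsilon>0$ there is a constant $K$ such that every member of the set is within $\epsilon$, in operator norm, of an operator of projective norm at most $K$.
\end{definition}

The projective norm dominates the operator norm, is submultiplicative, and is preserved by adjoints. So tameness is preserved by finite unions, by adjoints, and by taking products of members of two tame sets.

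\begin{lemma}\label{tame lem}
\begin{enumerate}[(i)]
\item Given finitely many operators $y_s:X_s\otimes Y_s\to X'_s\otimes Y'_s$, extend $\bigoplus_s y_s$ by zero to an operator
$$
\textstyle(\bigoplus_s X_s)\otimes(\bigoplus_s Y_s)\to(\bigoplus_s X_s')\otimes(\bigoplus_s Y'_s).
$$
Then $\|\bigoplus_s y_s\|_\wedge\leq\max_s\|y_s\|_\wedge$. In particular, the set of all finite direct sums of members of a tame set is tame.
\item If $1/2\leq d'/d\leq2$, then $\|\omega_{d'}\omega_d^*\|_\wedge\leq\sqrt2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), assume that $\|y_s\|_\wedge\leq1$ for all $s$. Write $y_s$ as the expectation of $a_s\otimes b_s$ for a random pair of contractions $(a_s,b_s)$. Let $\epsilon_s$ be uniform random signs, independent of each other and of these pairs. Then $\bigoplus_s y_s$ is the expectation of $(\bigoplus_s\epsilon_sa_s)\otimes(\bigoplus_s\epsilon_sb_s)$.

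For (ii), we may assume that $d\leq d'$. If $j:\C^d\to\C^{d'}$ is the inclusion, then
$$
\omega_{d'}\omega_d^*=(d'/d)^{1/2}(\omega_{d'}\omega_{d'}^*)(j\otimes j)(\omega_d\omega_d^*).
$$
Each of the three operators on the right has projective norm at most one, by line \eqref{omega}.
\end{proof}

\begin{proposition}\label{transfer}
For each $l\geq1$ there is a finite sequence of isometries $W_s:\C^l\to X_s\otimes Y_s$, $0\leq s\leq m$, with $m\geq 1$ and all the data depending on $l$, such that:
\begin{enumerate}[(i)]
\item $W_0$ and $W_m$ are the canonical identifications of $\C^l$ with $\C^l\otimes\C$ and $\C\otimes\C^l$, respectively;
\item the set of all operators $W_scW_{s'}^*$, where $l\geq1$, $|s-s'|\leq1$ and $c\in M_l$ is a contraction, is tame.
\end{enumerate}
\end{proposition}

\begin{proof}
Given $l$, let $k$ be a power of two with $k\geq\max\{2,l^3\}$, and put $r:=2^{lk/2}$. Every assertion of tameness below refers to the set obtained as $l$ and the other parameters vary.

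\medskip
\emph{Step 1: a Clifford algebra.} The complex Clifford algebra on $lk$ generators is $M_r$. Write $\gamma_{j,i}\in M_r$, for $1\leq j\leq l$ and $1\leq i\leq k$, for the generators, which are anticommuting self-adjoint unitaries. Let $\tau$ be the normalized trace. The map $x\mapsto(x\otimes1)\omega_r$ identifies $L^2(M_r,\tau)$ with $\C^r\otimes\C^r$, and takes conjugation by a unitary $u$ to $u\otimes\bar u$. The ordered products of distinct generators form an orthonormal basis. Define an isometry
$$
g:\C^l\otimes\C^k\to\C^r\otimes\C^r,\qquad e_j\otimes e_i\mapsto(\gamma_{j,i}\otimes1)\omega_r .
$$

A real orthogonal matrix $o$ on $\C^l\otimes\C^k$ induces an automorphism of the Clifford algebra, which is implemented by a unitary $u_o$. Thus $go=(u_o\otimes\bar u_o)g$. By the singular value decomposition, a real contraction is a convex combination of orthogonal matrices. Taking entrywise real and imaginary parts, we see that for each contraction $x$ on $\C^l\otimes\C^k$,
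\begin{equation}\label{gxg}
gxg^*=y\,gg^*\quad\text{for some $y$ with }\|y\|_\wedge\leq2 .
\end{equation}

Let $o$ be a random diagonal matrix whose entries are independent signs with mean $1/2$, and let $T$ be the expectation of $u_o\otimes\bar u_o$. Then $\|T\|_\wedge\leq1$, and $T$ multiplies a product of $n$ distinct generators by $2^{-n}$. So $gg^*=f(T)$, where $f$ is a fixed continuous function on $[0,1]$ with $f(1/2)=1$ that vanishes on $[0,1/4]\cup\{1\}$. Approximating $f$ uniformly by polynomials shows that the operators $gg^*$ form a tame set.

\medskip
\emph{Step 2: the chain.} For powers of two $d\leq r$ and $a\leq k$, define isometries on $\C^l$ by
\begin{align*}
V_d\xi&:=\xi\otimes\omega_d&&\in(\C^l\otimes\C^d)\otimes\C^d,\\
V_d'\xi&:=\omega_d\otimes\xi&&\in\C^d\otimes(\C^d\otimes\C^l),\\
U_a\xi&:=a^{-1/2}\textstyle\sum_{i\leq a}e_i\otimes g(\xi\otimes e_i)&&\in(\C^k\otimes\C^r)\otimes\C^r,\\
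U_a'\xi&:=a^{-1/2}\textstyle\sum_{i\leq a}g(\xi\otimes e_i)\otimes e_i&&\in\C^r\otimes(\C^r\otimes\C^k).
\end{align*}
The brackets indicate the decompositions $X\otimes Y$. Our sequence $(W_s)$ is
$$
V_1,V_2,V_4,\dots,V_r,\ \ U_k,U_{k/2},\dots,U_1,\ \ U'_1,U'_2,\dots,U'_k,\ \ V'_r,V'_{r/2},\dots,V'_1 .
$$
This satisfies (i). For (ii), let $c\in M_l$ be a contraction.

If $1/2\leq d'/d\leq2$, then $V_{d'}cV_d^*=c\otimes\omega_{d'}\omega_d^*$ has projective norm at most $\sqrt2$ by Lemma \ref{tame lem}. If $1/2\leq a'/a\leq2$, the same lemma lets us write $\omega_{a'}\omega_a^*=\sqrt2\sum_\nu t_\nu\,x_\nu\otimes x'_\nu$, with convex weights $t_\nu$ and contractions $x_\nu,x'_\nu$ on $\C^k$. By line \eqref{gxg},
$$
U_{a'}cU_a^*=\sqrt2\sum_\nu t_\nu\,x_\nu\otimes g(c\otimes x'_\nu)g^*=y\,(1\otimes gg^*)
$$
for some $y$ with $\|y\|_\wedge\leq2\sqrt2$. So these operators form a tame set. The primed isometries are handled in the same way. The operator $U_1'cU_1^*$ is $g(c\otimes e_{11})g^*$, multiplied on each side by an elementary tensor of contractions, so these operators also form a tame set. Up to adjoints, it remains to treat $U_kcV_r^*$ and its primed version.

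\medskip
\emph{Step 3: the junctions.} Define
$$
G:=k^{-1/2}\sum_{i,j}e_ie_j^*\otimes\gamma_{j,i}:\C^l\otimes\C^r\to\C^k\otimes\C^r .
$$
Then $U_k=(G\otimes1)V_r$. We have
$$
G^*G-1=k^{-1}\sum_{j\neq j'}e_{jj'}\otimes\sum_i\gamma_{j,i}\gamma_{j',i},
$$
and so orthonormality gives $(\mathrm{Tr}\otimes\tau)((G^*G-1)^2)=l(l-1)/k\leq1/l$. Let $p$ be the spectral projection of $G^*G$ for $[0,4]$, so that $\|Gp\|\leq2$. We bound the operator norm by the Hilbert-Schmidt norm, and use that $t\leq(t-1)^2$ for $t\geq4$, to get
$$
\|U_k-(Gp\otimes1)V_r\|^2\leq(\mathrm{Tr}\otimes\tau)((1-p)G^*G)\leq1/l .
$$
Thus $U_kcV_r^*$ is within $l^{-1/2}$ of $(Gp\otimes1)V_rcV_r^*$, which has projective norm at most $2\sqrt2$. Given $\epsilon>0$, this deals with all but finitely many $l$. For the remaining $l$ the operators lie in the unit balls of finitely many finite-dimensional spaces, on which the projective norm is bounded.

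For the primed version, line \eqref{omega} gives $(\gamma_{j,i}\otimes1)\omega_r=(1\otimes\gamma_{j,i}^T)\omega_r$. The $\gamma_{j,i}^T$ are again anticommuting self-adjoint unitaries, so the same argument applies on the right hand factor.
\end{proof}

\section{The $K$-homology of products of matrix algebras}\label{specker sec}

Specker \cite{Sp} proved that every homomorphism $\prod_\N\Z\to\Z$ is a finite linear combination of the coordinate maps. In this section we prove the analogous statement for $K$-homology. For a separable $C^*$-subalgebra $C$ of $\prod_{n\geq1}M_{l_n}$, we write $c_n$ for the $n^{\text{th}}$ coordinate of $c\in C$, and $\varepsilon_n\in K^0(C)$ for the class of the representation $c\mapsto c_n$.

\begin{theorem}\label{specker}
Let $C\subseteq\prod_nM_{l_n}$ be a separable $C^*$-subalgebra. Then there are corner inclusions $M_{l_n}\to M_{l'_n}$, and a separable $C^*$-subalgebra $C'\subseteq\prod_nM_{l_n'}$ containing $\bigoplus_nM_{l_n'}$ and the image of $C$, such that the image of the restriction map $K^*(C')\to K^*(C)$ is the subgroup generated by the classes $\varepsilon_n$.
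\end{theorem}

The idea is to use Sections \ref{kill sec} and \ref{transfer sec} to move $C$ into the second tensor factor in Lemma \ref{slant}. There it commutes exactly with the operator of any Fredholm module.

\begin{proof}
Enlarging $C$, we may assume that it contains the unit of the product. Apply Proposition \ref{transfer} with $l=l_n$ to get isometries $W_{n,s}:\C^{l_n}\to X_{n,s}\otimes Y_{n,s}$ for $0\leq s\leq m_n$. Put $X_n:=\bigoplus_sX_{n,s}$ and $Y_n:=\bigoplus_sY_{n,s}$. We regard the $W_{n,s}$ as isometries into $X_n\otimes Y_n$ with mutually orthogonal ranges. Embed each $Y_n$ isometrically in $\ell^2$, in such a way that the line $Y_{n,0}$ goes to the range of a fixed rank one projection $f$.

Let $r_n:=2(\dim X_n\dim Y_n)^2+1$. With notation as in Subsection \ref{shift sec}, choose integers $0<N(1)<N(2)<\cdots$ such that $d_{N(n)}\geq nr_n$. Put
$$
H_{[n]}:=\bigoplus_{j\leq N(n)}H_j,\qquad R:=\prod_n\B(X_n\otimes H_{[n]}),\qquad \HH:=\ell^2\otimes H,
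$$
and $J:=J(R,\HH)$. Elements of $R\otimes\B(\HH)$ are sequences of operators on the spaces $X_n\otimes H_{[n]}\otimes\ell^2\otimes H$. If $y$ acts on $X_n\otimes Y_n$ and $x$ acts on $H_{[n]}\otimes H$, we regard $y\otimes x$ as an operator on this space by reordering the factors and extending by zero.

\medskip
\emph{Step 1: two kinds of elements of $J$.} We claim the following.
\begin{enumerate}[(a)]
\item If $a_n\in\B(X_n)$ is a bounded sequence, then $J$ contains
$$
\Big((a_n\otimes f)\otimes\sum_{0<j<N(n)}q_j\Big)_n\quad\text{and}\quad\Big((a_n\otimes f)\otimes\sum_{j<N(n)}\Omega_{j+1}\Omega_j^*\Big)_n .
$$
\item If $y_n\in\B(X_n\otimes Y_n)$ is a tame sequence, then $J$ contains $(y_n\otimes q_{N(n)})_n$.
\end{enumerate}

Let $\kappa:\B(H)\to R$ be the completely positive map whose $n^{\text{th}}$ coordinate is compression to $H_{[n]}$, tensored with $1_{X_n}$. By Lemma \ref{shift}, $q':=(\kappa\otimes\id)(q)$ and $v':=(\kappa\otimes\id)(v)$ are in $J(R,H)$. Their $n^{\text{th}}$ coordinates are $1\otimes\sum_{j\leq N(n)}q_j$ and $1\otimes\sum_{j<N(n)}\Omega_{j+1}\Omega_j^*$. The elements in (a) are obtained by tensoring $q'$ and $v'$ with $f$ and then multiplying by elements of $R\otimes1$. So they are in $J$.

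For (b), first consider $\widehat q:=(1_{X_n\otimes Y_n}\otimes q_{N(n)})_n$. We have
$$
\widehat q=(a\otimes b)(q'\otimes1_{\ell^2}),\qquad a:=(1_{X_n}\otimes P_{N(n)})_n,\qquad b:=\sum_n1_{Y_n}\otimes P_{N(n)} .
$$
So $\widehat q\in R\otimes\B(\HH)$, and each slice $(\chi\otimes\id)(\widehat q\,)$ has the form $b(1\otimes x)$ with $x\in\K(H)$. This is compact, as $b(1\otimes P_j)$ has finite rank for each $j$. Hence $\widehat q\in J$.

As $J$ is closed, it is enough to prove (b) when $\|y_n\|_\wedge\leq1$ for all $n$. By Carath\'eodory's theorem we can write $y_n=\sum_{i=1}^{r_n}t_{n,i}\,a_{n,i}\otimes b_{n,i}$, with convex weights $t_{n,i}$ and contractions $a_{n,i}$ and $b_{n,i}$. Choose diagonal projections $p_{n,i}$ on $H_{N(n)}$ with sum one, whose normalized traces $t'_{n,i}$ satisfy $|t'_{n,i}-t_{n,i}|\leq1/d_{N(n)}$. Define contractions
$$
a':=\Big(\sum_ia_{n,i}\otimes p_{n,i}\Big)_n\in R,\qquad b':=\sum_n\sum_ib_{n,i}\otimes p_{n,i}\in\B(\HH).
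$$
As $q_{N(n)}(p_{n,i}\otimes p_{n,i'})q_{N(n)}$ is $t'_{n,i}q_{N(n)}$ for $i=i'$ and zero otherwise,
$$
\widehat q\,(a'\otimes b')\,\widehat q=(y'_n\otimes q_{N(n)})_n,\qquad\text{where }y'_n:=\sum_it'_{n,i}\,a_{n,i}\otimes b_{n,i}.
$$
This element is in $J$. Moreover $\|y_n-y_n'\|\leq r_n/d_{N(n)}\leq1/n$, so the sequence $((y_n-y_n')\otimes q_{N(n)})_n$ is in $R\otimes\K(\HH)\subseteq J$. This proves (b).

\medskip
\emph{Step 2: a cancellation argument.} Let $Z_{n,0},\dots,Z_{n,T_n}$ be the following isometries on $\C^{l_n}$, in order:
$$
W_{n,0}\otimes\Omega_0,\ \dots,\ W_{n,0}\otimes\Omega_{N(n)},\ \ W_{n,1}\otimes\Omega_{N(n)},\ \dots,\ W_{n,m_n}\otimes\Omega_{N(n)} .
$$
Here $W\otimes\Omega$ means $\xi\mapsto W\xi\otimes\Omega$. These isometries have mutually orthogonal ranges. Define three $*$-homomorphisms on $C$ and a partial isometry by
\begin{align*}
\Phi_0(c)&:=(Z_{n,0}c_nZ_{n,0}^*)_n,&\Psi(c)&:=\Big(\sum_{0<t<T_n}Z_{n,t}c_nZ_{n,t}^*\Big)_n,\\
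\Phi_1(c)&:=(Z_{n,T_n}c_nZ_{n,T_n}^*)_n,&w&:=\Big(\sum_{0\leq t<T_n}Z_{n,t+1}Z_{n,t}^*\Big)_n .
\end{align*}

Let $\iota:C\to R$ be the inclusion of the corners given by the subspaces $\C^{l_n}=X_{n,0}\otimes H_0$. Then $\Phi_0(c)=\iota(c)\otimes(f\otimes P_0)$, which is in $J$. Each of $\Psi(c)$ and $w$ is the sum of an element as in (a) and a sequence $(y_n\otimes q_{N(n)})_n$, where $y_n$ is, respectively,
$$
\sum_{s<m_n}W_{n,s}c_nW_{n,s}^*\quad\text{and}\quad\sum_{s<m_n}W_{n,s+1}W_{n,s}^* .
$$
These sequences are tame by Proposition \ref{transfer} and Lemma \ref{tame lem}(i). So $\Psi(c)$ and $w$ are in $J$. By (b), so is $\Phi_1(c)$.

Let $J_0\subseteq J$ be the separable $C^*$-algebra generated by $w$ and the images of $\Phi_0$, $\Phi_1$ and $\Psi$. These three maps have orthogonal ranges. We have $w^*w=(\Phi_0+\Psi)(1)$, and $w$ conjugates $\Phi_0+\Psi$ to $\Psi+\Phi_1$. Hence
\begin{equation}\label{swindle}
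[\Phi_0]=[\Phi_1]\quad\text{in }KK(C,J_0).
\end{equation}
Choose a separable $C^*$-subalgebra $C'\subseteq R$ that contains $\iota(C)$ and the $c_0$-sum of the factors of $R$, and is large enough that $J_0\subseteq C'\otimes\B(\HH)$. Then $J_0\subseteq J(C',\HH)$.

\medskip
\emph{Step 3: restricting a Fredholm module.} Each $\varepsilon_n$ is the restriction of the corresponding class of $C'$. Conversely, let $z=(\EE,\rho,F)$ be an even or odd Fredholm module over $C'$, with $F=F^*$. By Lemma \ref{slant} and line \eqref{swindle},
$$
\iota^*[z]=\Phi_0^*[\widehat z\,]=\Phi_1^*[\widehat z\,].
$$

Let $x_n$ be the projection onto the line $X_{n,m_n}$. The $n^{\text{th}}$ coordinate of $\Phi_1(c)$ is $(x_n\otimes c_n)\otimes q_{N(n)}$, where now $c_n$ acts on $Y_{n,m_n}=\C^{l_n}\subseteq\ell^2$. The element $\Phi_1(c)$ commutes with the projections $1\otimes P_j\in\B(\HH)$. Its product with $1\otimes P_j$ is its $n^{\text{th}}$ coordinate if $j=N(n)$, and is zero if $j$ is not a value of $N$. These projections sum strongly to the identity of $\EE\otimes\HH$. Therefore
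$$
(\rho\otimes\id)(\Phi_1(c))=\bigoplus_nQ_n\otimes c_n,\qquad Q_n:=(\rho\otimes\id)(x_n\otimes q_{N(n)}),
$$
where $Q_n$ is a projection on $\EE\otimes H_{N(n)}$. Let $\EE_n$ be its range, and put $F_n:=Q_n(F\otimes1)Q_n$. Compressing by $(\rho\otimes\id)(\Phi_1(1))$, we see that $\Phi_1^*[\widehat z\,]$ is represented by the unital Fredholm module
$$
\bigoplus_n\big(\EE_n\otimes\C^{l_n},\ c\mapsto1\otimes c_n,\ F_n\otimes1\big).
$$

In particular $\bigoplus_n(F_n^2-1)\otimes1$ is compact. So each $F_n^2-1$ is compact, and $\|F_n^2-1\|\to0$. Choose $n_0$ such that $F_n$ is invertible for $n>n_0$. Replacing these $F_n$ by $F_n|F_n|^{-1}$ is a compact perturbation, and it makes the sum over $n>n_0$ degenerate. Hence $\iota^*[z]$ is the sum of the classes of the first $n_0$ summands. The $n^{\text{th}}$ of these is $\mathrm{Index}(F_n)\varepsilon_n$ if $z$ is even, and is zero if $z$ is odd, as $K^1(\C)=0$.
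\end{proof}

\section{Realizing groups and pairings}\label{real sec}

In this section we prove the remaining results from the introduction. We treat countable groups first, and then pass to inverse limits.

\subsection{Countable groups}

\begin{proposition}\label{realize}
Let $C$ be separable, let $L^*$ be a countable $\Z/2$-graded abelian group, and let $\theta:L^*\to K^*(C)$ be a graded homomorphism. Then there are a separable $C^*$-algebra $D$, a class $\alpha\in KK(C,D)$, and an isomorphism $K^*(D)\cong L^*$ under which $\alpha^*=\theta$.
\end{proposition}

\begin{proof}
Assume first that $L^*$ is free. Using suspensions and direct sums, we may assume that it is concentrated in degree zero. If it has finite rank $r$, take $D=\C^r$. Otherwise, let $x_1,x_2,\ldots\in K^0(C)$ be the images of a basis.

By Cuntz's picture of $KK$-theory \cite{Cu}, after replacing $C$ by the $KK$-equivalent algebra $qC$ we may assume that each $x_n$ is the class of a $*$-homomorphism $\phi_n:C\to\K$. Let $\phi:=(\phi_n):C\to\prod_n\K$. As $C$ is separable, there are projections $p_n\in\K$, of finite ranks $l_n\geq1$, such that $\|\phi_n(c)-p_n\phi_n(c)p_n\|\to0$ for all $c\in C$. Let $C_0\subseteq\prod_n\K$ be generated by $\phi(C)$, $\bigoplus_n\K$ and $p:=(p_n)$. Then $a-pap\in\bigoplus_n\K$ for all $a\in C_0$, so $p$ is full in $C_0$. Hence the inclusion of $C_1:=pC_0p\subseteq\prod_nM_{l_n}$ in $C_0$ is a $KK$-equivalence. Composing $\phi$ with its inverse gives a class in $KK(C,C_1)$ that pulls $\varepsilon_n$ back to $x_n$.

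Apply Theorem \ref{specker} repeatedly to get $C_1\to C_2\to\cdots$, and let $D$ be the homotopy colimit. Each $C_k$ contains the $c_0$-sum of its coordinate algebras, so the classes $\varepsilon_n$ freely generate a subgroup of $K^0(C_k)$. The maps in the tower $(K^*(C_k))$ identify these subgroups with each other, and have image in them. So the inverse limit is free on the $\varepsilon_n$, and $\varprojlim^1$ vanishes. By line \eqref{milnor}, the composition $C\to C_1\to D$ has the required property.

In general, choose an exact sequence $0\to Z_1^*\to Z_0^*\to L^*\to0$ with $Z_0^*$ and $Z_1^*$ countable and free. By the free case there is $\alpha_0\in KK(C,D_0)$ with $K^*(D_0)=Z_0^*$, such that $\alpha_0^*$ is the composition $Z_0^*\to L^*\to K^*(C)$. Complete it to a triangle
$$
C\xrightarrow{\alpha_0}D_0\xrightarrow{\beta}N\to\Sigma C .
$$
The free group $Z_1^*$ lies in $\ker(\alpha_0^*)=\mathrm{im}(\beta^*)$, so its inclusion in $K^*(D_0)$ lifts to $K^*(N)$. By the free case again, there is $\alpha_1\in KK(N,D_1)$ with $K^*(D_1)=Z_1^*$, such that $\alpha_1\circ\beta$ induces the inclusion $Z_1^*\to Z_0^*$. Form a triangle
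$$
D\xrightarrow{\nu}D_0\xrightarrow{\alpha_1\circ\beta}D_1\to\Sigma D .
$$
Then $\nu^*$ identifies $K^*(D)$ with $Z_0^*/Z_1^*=L^*$. As $\beta\circ\alpha_0=0$, we have $\alpha_0=\nu\circ\alpha$ for some $\alpha\in KK(C,D)$. Finally, $\alpha^*=\theta$ because $\nu^*$ is onto.
\end{proof}

\begin{proof}[Proof of Theorem \ref{countable}]
Apply Corollary \ref{factor} to the class $\alpha$ from Proposition \ref{realize}.
\end{proof}

\subsection{Non-archimedean Polish groups}

\begin{proposition}\label{polish}
Let $P$ be a separable $C^*$-algebra satisfying the UCT. Let $L^*$ be a $\Z/2$-graded non-archimedean Polish abelian group, and let $\theta:L^*\to KL^*(P)$ be a continuous graded homomorphism. Then there are a separable $C^*$-algebra $A$, an $E$-equivalence $\phi\in KK(P,A)$, and a topological isomorphism $KL^*(A)\cong L^*$ under which $\phi^*=\theta$. If $K_*(P)$ is finitely generated, one can arrange that $K^*(A)=KL^*(A)$.
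\end{proposition}

\begin{proof}
Write $K_*(P)$ as an increasing union of finitely generated graded subgroups. Realize these by UCT algebras $P_n$, and the inclusions by classes $i_n\in KK(P_n,P_{n+1})$. The homotopy colimit satisfies the UCT and has the same $K$-theory as $P$. It is therefore $KK$-equivalent to $P$, and we may assume that it is $P$. The groups $K^*(P_n)$ are finitely generated, so $KL^*(P)=\varprojlim K^*(P_n)$ by Lemma \ref{lim lem}.

Choose a decreasing neighbourhood basis of zero in $L^*$ consisting of open graded subgroups $U_n$, with $U_n$ in the kernel of the continuous map $L^*\to KL^*(P)\to K^*(P_n)$. The quotients $L_n:=L^*/U_n$ are countable, $L^*=\varprojlim L_n$, and $\theta$ is the limit of maps $\theta_n:L_n\to K^*(P_n)$.

We will need surjections onto $K^*(P_n)$, so we enlarge $L_n$ to the countable group
$$
S_n:=L_n\oplus\bigoplus_{m\geq n}K^*(P_m).
$$
Let $\sigma_n:S_n\to K^*(P_n)$ be the sum of $\theta_n$ and the restriction maps. It is onto. Let $\rho_n:S_{n+1}\to S_n$ be the quotient map on the first summand and the inclusion on the second. Then $\sigma_n\rho_n=i_n^*\sigma_{n+1}$. The second summands have zero intersection, so $\varprojlim S_n=L^*$ as topological groups, and $\varprojlim\sigma_n=\theta$.

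We now construct algebras $A_n$ with $K^*(A_n)=S_n$, $E$-equivalences $\phi_n\in KK(P_n,A_n)$, and classes $a_n\in KK(A_n,A_{n+1})$, such that
\begin{equation}\label{induct}
\phi_n^*=\sigma_n,\qquad a_n^*=\rho_n,\qquad a_n\circ\phi_n=\phi_{n+1}\circ i_n .
\end{equation}
Theorem \ref{countable} gives $A_1$ and $\phi_1$. Given $\phi_n$, form a triangle
$$
P_n\xrightarrow{(\phi_n,-i_n)}A_n\oplus P_{n+1}\xrightarrow{(a,b)}N\to\Sigma P_n ,
$$
so that $a\circ\phi_n=b\circ i_n$. As $\phi_n$ is an $E$-equivalence, the long exact sequences in $E$-theory show that $b$ is one too. As $\sigma_n$ is onto in both degrees, the long exact sequence in $K$-homology shows that $(a^*,b^*)$ is an isomorphism
$$
K^*(N)\cong\{(x,y)\in S_n\oplus K^*(P_{n+1})\mid\sigma_n(x)=i_n^*(y)\}.
$$
So $(\rho_n,\sigma_{n+1})$ defines a homomorphism $S_{n+1}\to K^*(N)$. Theorem \ref{countable} realizes it by an $E$-equivalence $\psi\in KK(N,A_{n+1})$. Then $\phi_{n+1}:=\psi\circ b$ and $a_n:=\psi\circ a$ satisfy line \eqref{induct}.

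Let $A$ be the homotopy colimit of $(A_n)$. The classes $\phi_n$ extend to a morphism between the triangles in line \eqref{hocolim} for $P$ and for $A$. Its third component $\phi\in KK(P,A)$ is an $E$-equivalence. By Lemma \ref{lim lem}, $KL^*(A)=\varprojlim S_n=L^*$ and $\phi^*=\varprojlim\sigma_n=\theta$.

If $K_*(P)$ is finitely generated, we argue more simply, with $P_n=P$ for all $n$. Repeated use of Theorem \ref{countable} gives $E$-equivalences $P\to A_1\to A_2\to\cdots$ that realize $K^*(P)\leftarrow L_1\leftarrow L_2\leftarrow\cdots$. Let $A$ be the homotopy colimit. The maps $L_{n+1}\to L_n$ are onto, so the $\varprojlim^1$ term in line \eqref{milnor} vanishes. Lemma \ref{lim lem} then gives $K^*(A)=KL^*(A)=L^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (a). The groups $G_i$ are countable as $A$ is separable, $L^i$ is non-archimedean and Polish by (T2), and $\gamma^i$ is continuous by (T1). Let $P$ be as in Lemma \ref{uct lem}. By the UCT for $P$, there is $\phi\in KK(P,A)$ inducing the identity on $K$-theory. By naturality of $\delta$, the composition of $\phi^*:KL^i(A)\to KL^i(P)$ with the second projection in Lemma \ref{uct lem} is a continuous extension of $\delta^i$. So (b) holds.

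Conversely, assume (b), and let $\widetilde\delta^i$ be a continuous extension of $\delta^i$. With $P$ as in Lemma \ref{uct lem}, the pair $(\gamma^i,\widetilde\delta^i)$ is a continuous homomorphism $L^i\to KL^i(P)$. Let $A$ and $\phi$ be given by Proposition \ref{polish}. Then $\phi$ identifies $K_i(A)$ with $G_i$, and by naturality the two pairings of $A$ are $\gamma^i$ and $\delta^i$. The last two assertions follow from the same proposition, as $P$ is $KK$-equivalent to a commutative $C^*$-algebra.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
For (i) and (iii), apply Theorem \ref{main} with $L^0=L$, $L^1=0$ and $G_0=0$, and with $G_1=0$ or $G_1=T$ respectively. For (ii), apply Theorem \ref{kill} to any separable $C$ with the given $K$-theory.
\end{proof}

\begin{remark}\label{simple}
All of our conclusions depend only on the $KK$-equivalence class of $A$. A separable algebra $A$ is $KK$-equivalent to a unital one, namely the split extension of the Cuntz algebra $\mathcal{O}_2$ by $A\otimes\K$ given by a unital representation of $\mathcal{O}_2$ on $\ell^2$. By results of Kumjian \cite{Ku} and Pimsner \cite{Pi}, every separable unital $C^*$-algebra is $KK$-equivalent to a separable, unital, simple, purely infinite one. So the examples can be taken to have these properties.

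On the other hand, if $K_*(C)\neq0$ then the algebra $C^\flat$ of Theorem \ref{kill} is not $KK$-equivalent to any exact $C^*$-algebra $B$, as such an equivalence would be a non-zero element of $KK(C^\flat,B)$. We do not know whether $\delta$ is an isomorphism for every separable exact $C^*$-algebra.
\end{remark}

\end{document}
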